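\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\ball}{\mathcal B}
\newcommand{\e}{\mathbf e}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Convergence of projections without regularity]{On convergence of alternating and cyclic projections without regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Noll and Rondepierre showed that alternating projections between subanalytic sets converge locally with rate $\cO(k^{-\rho})$, provided one of the sets is H\"older regular. We remove this hypothesis, and also the restriction to two sets. Projections on finitely many closed sets definable in an arbitrary o-minimal structure, taken in any order, converge when started near a common point. For subanalytic sets and cyclic order the rate is $\cO(k^{-\rho})$, and for two sets we obtain the best exponent which the \L ojasiewicz inequality permits. The sequence of iterates may have infinite length.
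\end{abstract}

\maketitle

\section{Introduction}

A simple way to look for a common point of closed sets $A_1,\dots,A_p\subset\R^n$ is to project on them one after another, $x_{k+1}\in P_{A_{i(k)}}(x_k)$. For two sets this is the method of alternating projections. If the iterates are bounded, the steps tend to zero, and every set is used infinitely often, then all accumulation points lie in the intersection. The difficulty is to show that there is only one accumulation point, and that a sequence started near the intersection stays there and has steps tending to zero.

For subspaces, and for convex sets with a common point, convergence holds for every order of the projections \cite{prager,aharoni}. Borwein, Li and Yao \cite{borwein} give rates for convex semialgebraic sets. For general closed sets Bauschke and Noll \cite{bauschke-noll} constructed alternating projections with a continuum of accumulation points. Local linear convergence for two transversal sets was proved by Lewis, Luke and Malick \cite{luke} when one set is superregular, and by Drusvyatskiy, Ioffe and Lewis \cite{dil} in general. The results for three or more nonconvex sets in \cite{dao,ltt} require regularity both of the sets and of their intersection.

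Tangential intersection was treated in 2013 by Noll and Rondepierre \cite{nr}. They proved that alternating projections between closed subanalytic sets converge locally with rate $\cO(k^{-\rho})$ if one set is H\"older regular with respect to the other. Zhu and Li \cite{zhu} and Noll \cite{noll} extended this approach to the infeasible case, again under additional hypotheses on the sets or on the sequence. Without such hypotheses, it is shown in \cite[Section 7]{dil} that for two semialgebraic or definable sets, one of them bounded, the distance of the iterates to the intersection tends to zero if it is small at the start. To our knowledge, convergence of the iterates themselves has remained open, even for two compact semialgebraic sets.

Here we show that no regularity is needed. For any finite number of closed sets definable in any o-minimal structure, every bounded sequence of projections with steps tending to zero converges, and so does every sequence of projections which comes close enough to a common point (Theorem \ref{main}). The order of the sets and the choice among several nearest points are arbitrary. For subanalytic sets and cyclic or quasi-cyclic order the rate is $\cO(k^{-\rho})$ (Theorem \ref{rate}). For two sets we express $\rho$ through a \L ojasiewicz exponent (Theorem \ref{two}), and this value cannot be improved. For three or more sets our exponent is not explicit.

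The proof in \cite{nr} shows that the iterates have finite length. Without regularity this is false, already for semialgebraic curves in $\R^3$ (Example \ref{funnel}). We use instead an estimate of the displacement by the \emph{squares} of the steps, which for compact subanalytic sets reads
\begin{equation}\label{quadratic}
\|x_N-x_0\|^2\le c\sum_{k<N}\|x_{k+1}-x_k\|^2 .
\end{equation}
For lines and subspaces, estimates of this kind are due to Kirchheim, Kopeck\'a and M\"uller \cite{kkm}, who test the sequence against functions whose gradient is tangent to the sets. We test it against tangent velocity fields on finite sets, obtained by differentiating definable motions. These fields take the place of Lipschitz stratifications \cite{mostowski}, which need not exist in a general o-minimal structure. Such stratifications were recently used by Lai and Song \cite{lai} and by Chzhen and Schechtman \cite{chzhen} to follow subgradient sequences from one stratum to another, and our induction over the dimension is related to their work. Our two uses of Helly's theorem are adapted from the theory of Whitney's extension problem \cite{fefferman,bm,shvartsman}.

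The paper is organized as follows. Section \ref{prep} collects facts on definable sets. Section \ref{fields} introduces admissible fields, and section \ref{existence} constructs the two kinds we need. Section \ref{convergence} contains the displacement estimate and the convergence theorem. Rates are derived in section \ref{subanalytic}, and the examples in section \ref{examples} mark the limits of the results.

\section{Preparation}\label{prep}

For a nonempty closed set $A\subset\R^n$ we write $d_A(x)$ or $d(x,A)$ for the Euclidean distance from $x$ to $A$, $P_A(x)$ for the set of nearest points, and $N_A^p(a)=\{t(x-a):t\ge0,\ a\in P_A(x)\}$ for the proximal normal cone. Closed balls are denoted $\ball(x,r)$, and $\e$ is a fixed unit vector.

Let $A_1,\dots,A_p\subset\R^n$ be nonempty and closed. A \emph{projection sequence} satisfies $x_{k+1}\in P_{A_{i(k)}}(x_k)$ for arbitrary indices $i(k)$. Its step lengths are
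\[
h_k=\|x_{k+1}-x_k\|.
\]
It is \emph{quasi-cyclic} if, for some $Q$, each of $1,\dots,p$ occurs among any $Q$ consecutive indices $i(k)$. Alternating and cyclic projections are quasi-cyclic.

An \emph{o-minimal structure} is a class of subsets of the spaces $\R^d$ which contains the semialgebraic sets, is closed under Boolean operations, products and coordinate projections, and whose members in $\R$ are finite unions of points and intervals. Its members, and the maps whose graphs are members, are called \emph{definable}. Any set described by a first-order formula in definable data is definable. The structure is \emph{polynomially bounded} if each definable function $\R\to\R$ grows at most polynomially at infinity. We use the following facts, for which \cite{vdm} is a general reference.

\begin{itemize}
\item[(O1)] A definable function of one variable is $C^1$ and monotone on each of finitely many open intervals covering its domain up to finitely many points. In a definable family the number of intervals is bounded. Definable sets and functions have finite $C^1$ cell decompositions, and $\dim(\overline S\setminus S)<\dim S$ for nonempty definable $S$.
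\item[(O2)] A definable family of nonempty sets has a definable selection.
\item[(O3)] Every o-minimal structure is contained in one in which $\log$ and $\arctan$ are definable, namely its Pfaffian closure \cite{speissegger}.
\item[(O4)] If the structure is polynomially bounded and $h:(0,1)^2\to(0,\infty)$ is definable, then there are finitely many reals $r$ such that for each $u$ one of the quotients $h(u,t)/t^r$ has a limit in $(0,\infty)$ as $t\to0^+$ \cite{miller}.
\end{itemize}

We say that a definable property of $(u,t)\in(0,1)^2$ holds \emph{for most $u$} if the measure of the set of $u$ where it fails tends to $0$ as $t\to0^+$. For a bounded definable map $f$ on $(0,1)^2$, the integrals $\int_0^1\|\partial_uf\|\,du$ are bounded in $t$ by (O1). Hence for every $\epsilon>0$,
\begin{equation}\label{bv}
t\,\|\partial_uf(u,t)\|\le\epsilon\quad\text{for most }u.
\end{equation}

Put $\eta=1/(8\sqrt n)$. A \emph{$j$-sheet} is a set which, in suitable orthonormal coordinates $\R^j\times\R^{n-j}$, has the form
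\[
S=\sigma(\Omega),\qquad \sigma(\zeta)=(\zeta,f(\zeta)),
\]
with $\Omega\subset\R^j$ open and $f:\Omega\to\R^{n-j}$ definable and $C^1$, $\|Df\|\le\eta$. The $0$-sheets are the points. Every definable set is a finite union of sheets. Indeed, decompose it into $C^1$ cells on each of which the tangent space stays close to a fixed subspace. The orthogonal projection of such a cell on that subspace has finite fibres. So a cell decomposition in adapted coordinates splits it into sheets and a set of smaller dimension, to which induction applies.

\emph{In sections \ref{fields}--\ref{convergence} the sets $A_1,\dots,A_p$ are definable in an o-minimal structure.}

\section{Admissible fields}\label{fields}

In this section we introduce the objects against which projection sequences will be tested. For $y\in\R^n$ let $T(y)$ be the subspace of all vectors orthogonal to every cone $N^p_{A_i}(y)$ with $y\in A_i$. These subspaces form a definable family, and every projection sequence satisfies
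\begin{equation}\label{normal}
x_k-x_{k+1}\perp T(x_{k+1}).
\end{equation}

\begin{lemma}\label{tangent}
{\bf (Definable curves are tangent).}
A definable curve $y(t)$ satisfies $\dot y(t)\in T(y(t))$ for all but finitely many $t$.
\end{lemma}

\begin{proof}
Outside a finite set of parameters, $y$ is $C^1$ and $\{i:y(t)\in A_i\}$ is locally constant. If $y(t)\in P_{A_i}(x)$ at such a parameter, then $\|x-y(\cdot)\|^2$ has a local minimum at $t$, so $\langle\dot y(t),x-y(t)\rangle=0$.
\end{proof}

A \emph{field} is a map $V$, defined on a finite set $F\subset\R^n$ with at least two points, such that $V(x)\in T(x)$ for all $x\in F$. For distinct $x,y\in F$ we put
\[
\lambda_V(x,y)=\frac{\langle V(x)-V(y),x-y\rangle}{\|x-y\|^2}.
\]

\begin{definition}
{\bf (Admissible field).}
Let $L:(0,\infty)\to\R$. A field $V$ on $F$ is $L$-admissible if for all $x,y,\tilde y\in F$ with $x\ne y$ and $\|\tilde y-x\|\le\|y-x\|$,
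\begin{align}
\|V(\tilde y)-V(x)-\lambda_V(x,y)(\tilde y-x)\|&\le\|y-x\|,\label{shape}\\
\lambda_V(x,y)&\ge L(\|y-x\|).\label{stretch}
\end{align}
It is $(L,m)$-extendable if for every set $F'$ of at most $m$ points it extends to an $L$-admissible field on $F\cup F'$.
\end{definition}

\begin{remark}\label{motion}
Let the points of $F$ move with velocities $V$. Then $\lambda_V(x,y)$ is the derivative of $\log\|y-x\|$, and \eqref{shape} says that the vector $(\tilde y-x)/\|y-x\|$ of the unit ball moves with speed at most $1$. Thus shapes change slowly, while sizes may grow fast.
\end{remark}

Restrictions of $(L,m)$-extendable fields are $(L,m)$-extendable. The next lemma allows us to add points in several rounds. The argument is a standard one in Whitney's extension problem, cf.\ \cite{fefferman}.

\begin{lemma}\label{helly}
{\bf (Successive extension).}
For all $m,r$ there is $m'\ge m$, independent of $L$, such that every $(L,m')$-extendable field has an $(L,m)$-extendable extension to any $r$ further points.
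\end{lemma}

\begin{proof}
It suffices to treat $r=1$, where we take $m'=(n+1)m+1$. Let $V$ be given on $F$ and let $y\notin F$. For $|F'|\le m$, the $L$-admissible extensions of $V$ to $F\cup\{y\}\cup F'$ form a closed convex set. This set is bounded. Indeed, fix distinct $x,w\in F$. If $\|z-x\|\le\|w-x\|$, then \eqref{shape} for $(x,w,z)$ bounds the value at $z$. Otherwise \eqref{shape} for $(x,z,w)$ bounds $\lambda(x,z)$, and then \eqref{shape} for $(x,z,z)$ bounds the value at $z$.

So the values of these extensions at $y$ form a compact convex set in $\R^n$, one for each $F'$. Any $n+1$ of these sets meet, by the choice of $m'$. By Helly's theorem they have a common point, which we take as $V(y)$.
\end{proof}

For a field $V$ and points $a,b$ and $z\ne w$ of its domain, define
\[
W_V(a,b)=\tfrac12\langle V(a)+V(b),a-b\rangle,\qquad
q_{z,w}(y)=\langle V(z),y-z\rangle+\tfrac12\lambda_V(z,w)\|y-z\|^2 .
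\]
By \eqref{normal}, a projection step of length $h_k>0$ satisfies
\begin{equation}\label{onestep}
W_V(x_k,x_{k+1})=\tfrac12\lambda_V(x_k,x_{k+1})\,h_k^2 .
\end{equation}
We would like to add these identities. The function $W_V$ is not additive along a sequence, but it is close to the increments of the quadratics $q_{z,w}$.

\begin{lemma}\label{model}
{\bf (Quadratic model).}
Let $V$ satisfy \eqref{shape}, and put $s=\|w-z\|$ and $r=\max\{\|a-z\|,\|b-z\|\}$. Then
\[
\big|W_V(a,b)-\big(q_{z,w}(a)-q_{z,w}(b)\big)\big|\le
\begin{cases}
s\,\|a-b\|&\text{if }r\le s,\\
4r^3/s&\text{if }r\ge s.
\end{cases}
\]
\end{lemma}

\begin{proof}
For $q=q_{z,w}$ we have $q(a)-q(b)=\frac12\langle\nabla q(a)+\nabla q(b),a-b\rangle$, so we need to estimate $\|V(y)-\nabla q(y)\|$ for $y=a,b$. If $\|y-z\|\le s$, this is at most $s$ by \eqref{shape}. If $s<\|y-z\|\le r$, then \eqref{shape} for $(z,y,w)$ gives $|\lambda_V(z,y)-\lambda_V(z,w)|\le r/s$. With \eqref{shape} for $(z,y,y)$ we obtain $\|V(y)-\nabla q(y)\|\le r+r^2/s\le2r^2/s$. Finally, $\|a-b\|\le2r$.
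\end{proof}

\section{Sliding and expanding fields}\label{existence}

We now construct two kinds of extendable fields. The first kind slides a point along a sheet in a prescribed direction. The second kind stretches all small distances. Sliding may compress small distances, and the following notion measures by how much.

\begin{definition}
{\bf (Gauge).}
A definable function $g:(0,\infty)\to(0,\infty)$ with $g(s)\ge s$ is a gauge if for every definable $h:(0,1)^2\to(0,\infty)$ and every $\epsilon>0$ we have $t|\partial_uh|\le\epsilon\,g(h)$ for most $u$. We then put $L_g(s)=-g(s)/s$.
\end{definition}

\begin{proposition}\label{gauges}
{\bf (Existence of gauges).}
Every definable $g$ with $g(s)\ge s$ and $\int_0^\infty ds/g(s)<\infty$ is a gauge. In a polynomially bounded structure, $g(s)=s$ is a gauge.
\end{proposition}

\begin{proof}
In the first case, each interval of monotonicity of $h(\cdot,t)$ contributes at most $\int_0^\infty ds/g(s)$ to $\int_0^1|\partial_uh|/g(h)\,du$. By (O1) this integral is bounded in $t$, and Markov's inequality gives the claim.

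In the second case consider the exponents $r$ from (O4). By dominated convergence, the measure of the set of $u$ with $|\log(h/t^r)|>t^{-1/2}$ for all these $r$ tends to $0$. Over the complementary set, the integral of $|\partial_uh|/h$ is $\cO(t^{-1/2})$ by (O1). Markov's inequality applies again.
\end{proof}

\begin{proposition}\label{slide}
{\bf (Sliding fields).}
Let $g$ be a gauge, $S=\sigma(\Omega)$ a $j$-sheet with $j\ge1$, $m\in\mathbb N$ and $K>0$. There are a dense open definable set $\Omega'\subset\Omega$ and $M\ge1$ with the following property. If $\delta>0$, $\ball(\zeta,M\delta)\subset\Omega'$, $z=\sigma(\zeta)$, $w=z+\delta\e$, and $v$ is one of the vectors $\pm\partial_i\sigma(\zeta)$, then $\{z,w\}$ carries an $(L_g,m)$-extendable field with
\[
V(z)=K\delta v,\qquad|\lambda_V(z,w)|\le1 .
\]
\end{proposition}

\begin{proof}
1) We may fix $i$ and the sign, and we write the proof for $v=\partial_i\sigma(\zeta)$. For the other sign the velocities below are reversed. Call $\delta>0$ \emph{bad at} $\zeta\in\Omega$ if there is no field as required, and let $\beta(\zeta)\in[0,\infty]$ be the infimum of the bad values. Badness is a first-order condition, so $\beta$ is definable. Choose $\Omega'$ such that on each of its connected components either $\beta\equiv\infty$, or $\beta$ is $C^1$ and $\partial_i\beta$ has constant sign.

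Suppose no $M$ works. Then for every $t\in(0,1)$ there is a ball $\ball(\zeta,d)\subset\Omega'$ with $\beta(\zeta)<td$. Moving from $\zeta$ parallel to the $i$th basis vector $e_i$, in a direction in which $\beta$ does not increase, we find a segment of length $d$ on which $\beta<td$. By (O2) there are definable maps $\zeta_0(t)$, $d(t)>0$ and $\delta(u,t)<td(t)$ such that $\delta(u,t)$ is bad at $\zeta(u,t)=\zeta_0(t)+u\,d(t)e_i$ for all $(u,t)\in(0,1)^2$.

2) Put $z=\sigma(\zeta(u,t))$ and $w=z+\delta\e$. To any point $y$ depending definably on $(u,t)$ assign the velocity
\begin{equation}\label{velocity}
V(y)=K\,\frac{\delta}{d}\,\partial_uy ,
\end{equation}
and note that $K\delta/d\le Kt$. For finitely many such points and fixed $t$, this defines a field for all but finitely many $u$, by Lemma \ref{tangent} and because coincidences among the points are locally constant off a finite set. We have $V(z)=K\delta v$ and
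\[
\lambda_V(z,w)=Kt\,\partial_u\Big(\frac{\delta}{td}\Big).
\]
By \eqref{bv}, $|\lambda_V(z,w)|\le1$ for most $u$. Wherever this holds, badness of $\delta$ provides points $y_1,\dots,y_m$ to which the field on $\{z,w\}$ has no $L_g$-admissible extension. Choose them definably, and put $y_1=\dots=y_m=z$ at the other $(u,t)$.

3) Formula \eqref{velocity} extends the field to $y_1,\dots,y_m$. Let $x,y,\tilde y$ be among our $m+2$ points. Apply \eqref{bv} to the map which equals $(\tilde y-x)/\|y-x\|$ where $x\neq y$ and $\|\tilde y-x\|\le\|y-x\|$, and equals $0$ elsewhere. By Remark \ref{motion}, \eqref{shape} holds for most $u$. Next apply the gauge property to $h=\|y-x\|$, redefined as $1$ where it vanishes. This gives $|\lambda_V(x,y)|\le Kt|\partial_uh|/h\le g(h)/h$ for most $u$. So the extension is $L_g$-admissible for most $u$, which contradicts the choice of $y_1,\dots,y_m$.
\end{proof}

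We turn to the second kind of field. It is essential that the functions $L_0$ and $g$ in the next statement do not depend on $m$, because $m$ will later be determined by $g$.

\begin{proposition}\label{expand}
{\bf (Expanding fields).}
Let $\bar x\in\R^n$. In a suitable larger o-minimal structure there are a positive definable function $L_0$ and a gauge $g$ with
\begin{equation}\label{dominate}
g(s)/s=o(L_0(s))\qquad(s\to0^+),
\end{equation}
such that the following holds. For every $m$ there is $\epsilon>0$ for which the zero field on $\{\bar x,\bar x+\e\}$ is $(L,m)$-extendable with $L(s)=\epsilon L_0(s)-1-s$.
\end{proposition}

The proof needs two lemmas. By (O3) we may assume that $\log$ and $\arctan$ are definable. Call a field \emph{pinned} if it vanishes at those of the points $\bar x,\bar x+\e$ which belong to its domain. The function $\Lambda(r)=1+\log^2r$ satisfies
\[
\Lambda(r)\le2r\ \text{ for }r\ge1,\qquad\Lambda(r_1\cdots r_k)\le k\big(\Lambda(r_1)+\dots+\Lambda(r_k)\big).
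\]
For a function $L\ge0$ and a field $V$ on $F$, let the \emph{defect} $\kappa_L(V)$ be the least $\kappa\ge0$ such that for all $x\in F$ and $y,\tilde y\in F\setminus\{x\}$,
\begin{align}
\|V(y)-V(x)-\lambda_V(x,y)(y-x)\|&\le\kappa\|y-x\|,\label{d1}\\
|\lambda_V(x,y)-\lambda_V(x,\tilde y)|&\le\kappa\,\Lambda\big(\|y-x\|/\|\tilde y-x\|\big),\label{d2}\\
\lambda_V(x,y)&\ge L(\|y-x\|)-\kappa(1+\|y-x\|).\label{d3}
\end{align}
The defect is convex in $V$, and the defect $\kappa_0$ belonging to $L=0$ is sublinear.

\begin{lemma}\label{small}
{\bf (Few points).}
Let $N_0=4^{n+1}$. There are $t_0>0$ and a definable $C^1$ function $\psi$ on $(0,t_0]$ with $\psi(0^+)=0$ and $\psi'>0$, such that the function
\[
L_0(s)=\frac1{s\psi'(s)}\ \ (s\le t_0),\qquad L_0(s)=L_0(t_0)\ \ (s>t_0)
\]
has the following properties. It is nonincreasing, $L_0(0^+)=\infty$, and $sL_0(s)$ is nondecreasing. Every set $F$ with $2\le|F|\le N_0$ carries a pinned field with $\kappa_{L_0}(V)\le N_0^2+L_0(t_0)$.
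\end{lemma}

\begin{proof}
1) For $|F|\le N_0$ and $x,y\in F$ at distance $t>0$, let $k(F,x,y)\in[0,\infty]$ be the infimum of $\kappa_0(V)$ over the pinned fields on $F$ with $\lambda_V(x,y)=1/t$. Let $k(t)$ be the supremum of these numbers for given $t$. We represent $F$ by an $N_0$-tuple, with repetitions allowed. By (O2) there is a definable curve $(F(t),x(t),y(t))$ with $\|x(t)-y(t)\|=t$ and
\[
k(F(t),x(t),y(t))\ge\tfrac12\min\{k(t),1/t\}.
\]
For small $t$ its velocities form a pinned field $V_t$ with $\lambda_{V_t}(x(t),y(t))=1/t$, by Lemma \ref{tangent} and (O1).

2) We estimate $\kappa_0(V_t)$ for small $t$. In \eqref{d1}, the least admissible $\kappa$ is the speed of a unit vector. In \eqref{d2} it is the speed of $\arctan\log$ of a ratio of distances. For \eqref{d3} let $s(t)$ be the distance of the two points. If $s(0^+)=0$, then $\dot s\ge0$ and $\kappa=0$ will do. Otherwise $1/s$ is bounded, and its speed $|\dot s|/s^2$ will do. Hence $\kappa_0(V_t)\le\sum_i|\dot\tau_i(t)|$ for finitely many bounded definable functions $\tau_i$. These are monotone near $0$, so the sum equals $\dot\tau$, where $\tau=\sum_i|\tau_i-\tau_i(0^+)|$.

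The definable function $t\dot\tau(t)$ has a limit at $0$, which is $0$ because $\dot\tau$ is integrable. So $\min\{k(t),1/t\}\le2\dot\tau(t)<1/t$ for small $t$. With $\psi(t)=2\tau(t)+\sqrt t$ we obtain $k(t)<\psi'(t)$. Since $\psi'(t)\to\infty$ and $t\psi'(t)\to0$, (O1) gives the stated properties of $L_0$ for small $t_0$.

3) Let $|F|\le N_0$. For each pair $x,y\in F$ at distance $t\in(0,t_0]$, take a pinned field with $\kappa_0\le\psi'(t)$ and $\lambda(x,y)=1/t$, and divide it by $\psi'(t)$. The result has $\kappa_0\le1$ and $\lambda(x,y)=L_0(t)$. The sum of these fields over all such pairs is as required.
\end{proof}

The same argument works for any number of points, but then $L_0$ depends on that number. We avoid this by a clustering argument, modelled on the reduction of finiteness numbers by Bierstone and Milman \cite{bm} and Shvartsman \cite{shvartsman}.

\begin{lemma}\label{many}
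{\bf (Many points).}
Let $L_0$ be as in Lemma \ref{small}. For every $N$ there is $\kappa(N)\ge1$ such that every set $F$ with $2\le|F|\le N$ carries a pinned field with $\kappa_{L_0}(V)\le\kappa(N)$.
\end{lemma}

\begin{proof}
1) We use induction. Let $|F|=N>N_0$ and $\kappa=\kappa(N-1)$. The constants in $\cO(\cdot)$ will depend only on $N$ and $\kappa$.

A subset of $F$ of diameter $s>0$ splits into two nonempty parts at distance at least $s/N$, as one sees by projecting it on a diameter. Split $F$ in this way, set the part with fewer points aside, and continue with the other part until a single point $z$ remains. We obtain a partition $F=F_1\cup\dots\cup F_r\cup\{z\}$ with $r\ge\log_2N>2n+2$. Put $F_{r+1}=\{z\}$ and let $s_i$ be the diameter of $F_i\cup\dots\cup F_{r+1}$. Then $s_1\ge\dots\ge s_r>0$, and
\begin{equation}\label{cluster}
s_i/N\le\|x-y\|\le s_i\qquad(x\in F_i,\ y\in F_k,\ i<k\le r+1).
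\end{equation}
Pick $y_i\in F_i$ for $i\le r$. For $i\le k\le r$ put $d_{ik}=d_{ki}=K\sum_{i\le l<k}\Lambda(s_l/s_{l+1})$. These numbers satisfy the triangle inequality, and for a suitable $K=\cO(1)$,
\begin{equation}\label{dik}
\kappa\,\Lambda\big(\|y_i-z\|/\|y_k-z\|\big)\le d_{ik}\le KN\Lambda(s_i/s_k)\qquad(i<k).
\end{equation}

2) Let $\Gamma_i$ be the convex set of all pairs $(V(z),\lambda_V(z,y_i))$, where $V$ is a pinned field on $F_i\cup\{z\}$ with $\kappa_{L_0}(V)\le\kappa$. For $i<k$ let $\Gamma_{ik}$ be the convex set of all $v\in\R^n$ for which there are numbers $\lambda_{ik},\lambda_{ki}$ with
\[
(v,\lambda_{ik})\in\Gamma_i,\qquad(v,\lambda_{ki})\in\Gamma_k,\qquad|\lambda_{ik}-\lambda_{ki}|\le d_{ik}.
\]
Any $n+1$ of the sets $\Gamma_{ik}$ involve at most $2n+2<r$ of the parts $F_i$. The induction hypothesis applies to the union of these parts with $\{z\}$. By \eqref{d2} and \eqref{dik}, the value at $z$ of the resulting field lies in all $n+1$ sets. By Helly's theorem some $v$ lies in every $\Gamma_{ik}$.

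Fix numbers $\lambda_{ik}$ for this $v$, and put $\alpha_i=\min_{k\ne i}\lambda_{ik}$, $\beta_i=\max_{k\ne i}\lambda_{ik}$. Then $\alpha_i\le\beta_k+d_{ik}$ for all $i,k$. Hence the numbers $\lambda_i=\min_k(\beta_k+d_{ik})$ lie in $[\alpha_i,\beta_i]$, and so
\[
(v,\lambda_i)\in\Gamma_i,\qquad|\lambda_i-\lambda_k|\le d_{ik}.
\]
The corresponding fields on the sets $F_i\cup\{z\}$ agree at $z$. Together they form a pinned field $V$ on $F$.

3) We estimate its defect. For $x\in F_i$, \eqref{d1} and \eqref{d2} on $F_i\cup\{z\}$ give $V(x)=v+\lambda_i(x-z)+\cO(s_i)$. For $i<k\le r$ we have $|\lambda_i-\lambda_k|s_k=\cO(s_i)$ by \eqref{dik}, so the same formula holds for all $x\in F_i\cup\dots\cup F_{r+1}$. With \eqref{cluster} we obtain, for $x\in F_i$, $y\in F_k$ and $i<k\le r+1$,
\begin{equation}\label{cross}
V(x)-V(y)=\lambda_i(x-y)+\cO(\|x-y\|),\qquad\lambda_V(x,y)=\lambda_i+\cO(1).
\end{equation}
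So \eqref{d1} holds on $F$ with a constant $\cO(1)$.

Consider \eqref{d2} for $x\in F_i$, $i\le r+1$. If $y,\tilde y\in F_i$, it holds by construction. If $y,\tilde y\notin F_i$, it holds with a constant $\cO(1)$ by \eqref{cluster}, \eqref{dik} and \eqref{cross}. If $\tilde y\in F_i$ and $y\notin F_i$, compare both $\lambda_V(x,\tilde y)$ and $\lambda_V(x,y)$ with $\lambda_V(x,z)$, using \eqref{d2} on $F_i\cup\{z\}$ and the previous case. Since $\|\tilde y-x\|\le N\|z-x\|\le N^2\|y-x\|$, both differences are $\cO(\Lambda(\|y-x\|/\|\tilde y-x\|))$.

Finally, \eqref{d3} holds within each $F_i$. For a pair as in \eqref{cross} at distance $s$ we have $\|y_i-z\|\le Ns$, and hence
\[
\lambda_V(x,y)\ge L_0(Ns)-\cO(1+s)\ge L_0(s)/N-\cO(1+s).
\]
Therefore the field $NV$ has defect $\kappa_{L_0}(NV)=\cO(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{expand}]
Put $g(s)=s+s^2+sL_0(s)\sqrt{\psi(\min\{s,t_0\})}$. Then \eqref{dominate} holds. Since $1/g(s)\le s^{-2}$, and $1/g\le\psi'/\sqrt\psi$ on $(0,t_0]$, Proposition \ref{gauges} shows that $g$ is a gauge.

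Given $m$, put $\kappa=\kappa(m+2)$ and $\epsilon=1/(3\kappa)$. For $|F'|\le m$ let $V$ be the pinned field on $\{\bar x,\bar x+\e\}\cup F'$ from Lemma \ref{many}. By \eqref{d1}, \eqref{d2} and $\Lambda(r)\le2r$, the left side of \eqref{shape} is at most $3\kappa\|y-x\|$. Together with \eqref{d3}, this shows that $\epsilon V$ is an $L$-admissible extension of the zero field.
\end{proof}

\section{Convergence}\label{convergence}

In this section we first extend the one-step identity \eqref{onestep} to sequences of any length, and then deduce convergence. A \emph{chain} is a finite projection sequence $x_0,\dots,x_N$ from which the steps of length zero have been deleted. Given a gauge $g$ and a function $L$, its radius, energy and gain are
\[
R=\max_k\|x_k-x_0\|,\qquad E=\sum_{k<N}h_k\,g(h_k),\qquad G_L=\frac12\sum_{k<N}L(h_k)h_k^2 .
\]
We call the chain \emph{$(c,m)$-good} if
\begin{equation}\label{good1}
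R^2\le cE,
\end{equation}
and if, for every $L$ and every $(L,m)$-extendable field $V$ defined at $x_0$ and $x_N$,
\begin{equation}\label{good2}
W_V(x_0,x_N)\ge G_L-cE .
\end{equation}
By \eqref{onestep} and $g(s)\ge s$, chains with at most one step are $(c,m)$-good for all $c\ge1$ and all $m$. The following lemma joins good chains. Its point is that $m_1$ does not depend on their number.

\begin{lemma}\label{join}
{\bf (Concatenation).}
For every $m$ there is $m_1$ with the following property. Let a chain from $y_0$ to $y_J$ be cut at $y_0,y_1,\dots,y_J$ into $(c,m)$-good blocks. Let $z\ne w$, put $r_i=\|y_i-z\|$, and suppose $\delta=\|w-z\|\ge8\max_ir_i$. Then every $(L,m_1)$-extendable field $V$ on $\{z,w\}$ satisfies
\[
q_{z,w}(y_0)-q_{z,w}(y_J)\ge G_L-cE-16\sum_{0<i<J}r_i^2-2\delta(r_0+r_J).
\]
\end{lemma}

\begin{proof}
1) Apply Lemma \ref{helly} twice to find $m_1\ge m$ with this effect: for each $s\in(0,\delta)$ the field $V$ has an extension $V_s$ to $z+s\e$, which in turn has an $(L,m)$-extendable extension to any two further points. Put $\lambda(s)=\lambda_{V_s}(z,z+s\e)$. By \eqref{shape},
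\begin{equation}\label{ls}
|\lambda(s)-\lambda_V(z,w)|\le\delta/s .
\end{equation}
Let $\gamma_i$ be the value of $G_L-cE$ for the block from $y_i$ to $y_{i+1}$, and let $\bar r_i=\max\{r_i,r_{i+1}\}$. Extend $V_s$ to $y_i,y_{i+1}$. Then \eqref{good2} and Lemma \ref{model} give
\begin{equation}\label{block}
\langle V(z),y_i-y_{i+1}\rangle+\tfrac12\lambda(s)(r_i^2-r_{i+1}^2)\ge\gamma_i-4\bar r_i^{\,3}/s\qquad(0<s\le\bar r_i).
\end{equation}

2) For $0<s\le\max_ir_i$ let $\hat s$ be the least $r_i$ with $r_i\ge s$, and put
\[
\Phi_i=\langle V(z),y_i-z\rangle+\int_0^{r_i}\lambda(\hat s)\,s\,ds .
\]
We claim that $\Phi_i-\Phi_{i+1}\ge\gamma_i-8\bar r_i^{\,2}$. If $r_i\ne r_{i+1}$, write \eqref{block} at $\hat s$ and average with weight $s\,ds$ over the interval between $r_i$ and $r_{i+1}$. The left side becomes $\Phi_i-\Phi_{i+1}$, and the average of $1/\hat s\le1/s$ is at most $2/\bar r_i$. If $r_i=r_{i+1}>0$, take $s=r_i$ in \eqref{block}. If $r_i=r_{i+1}=0$, the claim reads $0\ge\gamma_i$, which is \eqref{good2}.

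Now sum over $i$, using $\bar r_i^{\,2}\le r_i^2+r_{i+1}^2$. At the two ends we have $8r_i^2\le\delta r_i$, and $|\Phi_i-q_{z,w}(y_i)|\le\delta r_i$ by \eqref{ls}. This gives the result.
\end{proof}

\begin{theorem}\label{displacement}
{\bf (Displacement estimate).}
For every gauge $g$ there are $c\ge1$ and $m$ such that all chains are $(c,m)$-good. In particular, \eqref{quadratic} holds if the structure is polynomially bounded.
\end{theorem}

\begin{proof}
1) Call a definable set $Y$ \emph{exceptional} if there are $c,m,M_0\ge1$ such that every chain with $\ball(x_0,M_0R)\cap Y=\emptyset$ is $(c,m)$-good. Trivially $\R^n$ is exceptional, and we have to show that the empty set is. Since definable sets are finite unions of sheets, it suffices to prove the following and to apply it repeatedly to a sheet of largest dimension.

\smallskip
\emph{If $Y_0\cup S$ is exceptional, where $Y_0$ is definable and $S$ is a $j$-sheet, then $Y_0\cup Y'$ is exceptional for some definable $Y'$ of dimension less than $j$, empty if $j=0$.}
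\smallskip

Let $c,m,M_0$ be the constants of $Y_0\cup S$, and let $m_1$ be given by Lemma \ref{join}. Write $S=\sigma(\Omega)$. If $j\ge1$, take $\Omega'$ and $M$ from Proposition \ref{slide}, applied with $m_1$ and $K=32\sqrt n$. If $j=0$, take $\Omega'=\Omega$ and $M=1$. Put
\[
Y'=\overline S\setminus\sigma(\Omega'),\qquad M_1=M_0+96(M+1)M_0 .
\]
Consider a chain with $R>0$ such that $\ball(x_0,M_1R)$ misses $Y_0\cup Y'$. We may assume that some $z^*=\sigma(\zeta^*)\in S$ lies in $\ball(x_0,M_0R)$, for otherwise the chain is $(c,m)$-good. Put $\delta=48M_0R$. Below, $C$ denotes constants independent of the chain and of $L$.

The ball $D=\ball(\zeta^*,(M+1)\delta)$ lies in $\Omega'$. Indeed, $\zeta^*\in\Omega'$, and if a segment from $\zeta^*$ in $D$ left $\Omega'$, then at its first exit $\sigma$ would have a limit in $Y'\cap\ball(x_0,M_1R)$. Hence $f$ is $\eta$-Lipschitz on $D$. Write $y=(y',y'')\in\R^j\times\R^{n-j}$, and for $y'\in D$ define the \emph{height}
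\[
H(y)=\|y-\sigma(y')\|=\|y''-f(y')\| .
\]
This function is $2$-Lipschitz and vanishes on $S$. All points $y,\tilde y$ of the chain lie within $2M_0R$ of $z^*$, so they satisfy
\begin{equation}\label{height}
H(y)\le2d_S(y)\le4M_0R,\qquad\|y-\sigma(\tilde y')\|\le\delta/8,\qquad\ball(y',M\delta)\subset\Omega'.
\end{equation}
Put $\vartheta(y)=H(y)/(8M_0)$. Since $Y_0\cup S$ is exceptional, \eqref{height} shows:
\begin{equation}\label{sub}
\text{a subchain which starts at $y$ and stays in $\ball(y,\vartheta(y))$ is $(c,m)$-good.}
\end{equation}

2) Let $H^*$ be the largest height on the chain, attained at $x_k$, and put $\vartheta=\vartheta(x_k)\le R/2$. We claim that
\begin{equation}\label{hmax}
H^*\le C\sqrt E .
\end{equation}
Take the longest subchain through $x_k$ which stays in $\ball(x_k,\vartheta/4)$. Its first point has height at least $H^*/2$ and its radius is at most $\vartheta/2$, so it is $(c,m)$-good by \eqref{sub}. As $\vartheta/2<R$, it is not the whole chain, and a step adjacent to it has an end outside the ball. Hence $\vartheta/4\le2\sqrt{cE}+\sqrt E$, which proves \eqref{hmax}.

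3) We cut the chain into good blocks. Suppose it has been cut up to $y=x_k$, $k<N$. If the rest stays in $\ball(y,\vartheta(y))$, it forms the last block. Otherwise let $x_l$ be the first later point outside this ball. The next blocks are then $x_k,\dots,x_{l-1}$ (if $l>k+1$) and the single step from $x_{l-1}$ to $x_l$. All blocks are $(c,m)$-good.

In the second case $H(x_{l-1})\le2H(y)$, and by \eqref{good1} the number $H(y)^2$ is at most $C$ times the energy of the new blocks. This accounts for all cut points but at most two, for which we use \eqref{hmax}. Thus
\begin{equation}\label{cuts}
\sum_{\text{cut points }y}H(y)^2\le CE .
\end{equation}
Moreover, every point of the chain lies within $H^*$ of a cut point.

4) We group the blocks into \emph{legs}. Let $a_1=x_0$. Given a cut point $a_i$ other than the last, let $a_{i+1}$ be the first later cut point $y$ with $\|y'-a_i'\|>H(y)$, or the last cut point if there is none. This defines legs from $a_i$ to $a_{i+1}$ for $i=1,\dots,I$, with $a_{I+1}=x_N$. Put
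\[
z_i=\sigma(a_i'),\quad w_i=z_i+\delta\e,\quad H_i=H(a_i),\quad t_i=\|a_{i+1}'-a_i'\| .
\]
Then $H_{i+1}<t_i$ for $i<I$. Every point $y$ of the chain satisfies $\|y-z_i\|\le H(y)+2\|y'-a_i'\|$. Hence the interior cut points of leg $i$ satisfy $\|y-z_i\|\le3H(y)$, and
\[
\ell_i:=\|a_i-z_i\|+\|a_{i+1}-z_i\|\le H_i+H_{i+1}+2t_i .
\]
Let $E_i$ and $G_{L,i}$ be the energy and the gain of leg $i$. Put $E_i^*=cE_i+144\sum H(y)^2$, summing over its interior cut points. Then $\sum_iE_i^*\le CE$ by \eqref{cuts}. By \eqref{height} and Lemma \ref{join}, every $(L,m_1)$-extendable field on $\{z_i,w_i\}$ satisfies
\begin{equation}\label{leg}
q_{z_i,w_i}(a_i)-q_{z_i,w_i}(a_{i+1})\ge G_{L,i}-E_i^*-2\delta\ell_i .
\end{equation}

5) We bound $\sum_i\ell_i$ by means of sliding fields. Consider a leg with $t_i>H_{i+1}$. Then $j\ge1$, $\ell_i\le H_i+3t_i$, and $\|a_{i+1}''-a_i''\|\le H_i+2t_i$. Some coordinate of $a_{i+1}'-a_i'$ has modulus at least $t_i/\sqrt n$. By the choice of $\eta$, one of the vectors $v=\pm\partial_k\sigma(a_i')$ therefore satisfies
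\[
\sqrt n\,\langle v,a_{i+1}-a_i\rangle\ge t_i-\tfrac18(H_i+2t_i).
\]
Insert the field of Proposition \ref{slide} for this $v$ in \eqref{leg}. Since $|\lambda_V(z_i,w_i)|\le1$, the left side is at most $-K\delta\langle v,a_{i+1}-a_i\rangle+\delta\ell_i$. On the right side $G_{L_g,i}=-E_i/2\ge-E_i^*$. With $K=32\sqrt n$ we get
\[
24t_i-4H_i\le2E_i^*/\delta+3(H_i+3t_i),\qquad\text{hence}\qquad t_i\le E_i^*/\delta+\tfrac12H_i .
\]
Now $H_1\le H^*$ and $H_i<t_{i-1}$ for $2\le i\le I$. Only the last leg can violate $t_i>H_{i+1}$, and then $t_I\le H^*$. Summation gives $\sum_it_i\le CE/\delta+3H^*$, and so
\begin{equation}\label{length}
\sum_i\ell_i\le4\sum_it_i+2H^*\le CE/\delta+C\sqrt E .
\end{equation}
We have $\|a_{i+1}-a_i\|\le\ell_i$, and each point of the chain lies within $5H^*$ of some $a_i$. Therefore $R\le CE/R+C\sqrt E$, which implies $R^2\le CE$. This is \eqref{good1} with a new constant. By \eqref{length} it also gives $\delta\sum_i\ell_i\le CE$.

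6) It remains to prove \eqref{good2}. Apply Lemma \ref{helly} twice to find $m_2\ge m$ with this effect: an $(L,m_2)$-extendable field $V$, defined at $x_0$ and $x_N$, has an extension to $w=x_0+\delta\e$, which in turn has an $(L,m_1)$-extendable extension to any four further points. Fix the first extension and put $q=q_{x_0,w}$.

For each leg separately, extend further to $z_i,w_i,a_i,a_{i+1}$. By the first case of Lemma \ref{model}, both $q(a_i)-q(a_{i+1})$ and the left side of \eqref{leg} differ by at most $\delta\ell_i$ from the value $W(a_i,a_{i+1})$ of this extension. Hence
\[
q(a_i)-q(a_{i+1})\ge G_{L,i}-E_i^*-4\delta\ell_i .
\]
The function $q$ is the same for all legs. Summing, and using Lemma \ref{model} once more, we obtain
\[
W_V(x_0,x_N)\ge q(x_0)-q(x_N)-\delta R\ge G_L-CE .
\]
So the chain is $(C,m_2)$-good, and $Y_0\cup Y'$ is exceptional. The last assertion of the theorem follows with Proposition \ref{gauges}.
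\end{proof}

We now insert an expanding field in \eqref{good2}, so that the gain outweighs the error. Fix a gauge $g$ with constants $c,m$ from Theorem \ref{displacement}, and let $m'$ be given by Lemma \ref{helly} for two further points.

\begin{definition}
{\bf (Trapping radius).}
A number $r\in(0,1]$ is a trapping radius at $\bar x$ for the gauge $g$ if the zero field on $\{\bar x,\bar x+\e\}$ is $(L,m')$-extendable, where $L(s)=26c\,g(s)/s$ for $s\le r$ and $L(s)=-1-s$ for $s>r$.
\end{definition}

\begin{lemma}\label{trap}
{\bf (Fej\'er-type estimate).}
Every $\bar x\in\R^n$ has a trapping radius for the gauge of Proposition \ref{expand}. In a polynomially bounded structure it has one for $g(s)=s$. If $r$ is a trapping radius at $\bar x$, then every chain with steps $h_k\le r$ from $a\in\ball(\bar x,1)$ to $b\in\ball(\bar x,1)$ satisfies
\begin{equation}\label{fejer}
\sum_kh_k^2\le\|a-b\|,\qquad\|b-\bar x\|\le2\|a-\bar x\| .
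\end{equation}
\end{lemma}

\begin{proof}
Both gauges satisfy \eqref{dominate}. For the first one we apply Theorem \ref{displacement} in the larger structure, for the second in the given one. Extendability does not refer to the structure. Take $\epsilon$ from Proposition \ref{expand} for $m'$. For small $r$ we have $26c\,g(s)/s\le\epsilon L_0(s)-1-s$ on $(0,r]$, and such an $r$ is a trapping radius.

Now let $V$ be an $(L,m)$-extendable extension of the zero field to $a,b$. The chain has $G_L=13cE$, so \eqref{good2} gives $W_V(a,b)\ge12cE$. By \eqref{shape}, $\|V(a)\|,\|V(b)\|\le1$. Hence $W_V(a,b)\le\|a-b\|$, which proves the first estimate.

Suppose $s=\|b-\bar x\|>2\|a-\bar x\|$. Then $cE\ge\|a-b\|^2>s^2/4$ by \eqref{good1}, so $W_V(a,b)>3s^2$. On the other hand, $V(\bar x)=0$ and $\lambda_V(\bar x,b)\ge-2$. Lemma \ref{model} with $z=\bar x$ and $w=b$ gives
\[
W_V(a,b)\le\tfrac12\lambda_V(\bar x,b)\big(\|a-\bar x\|^2-s^2\big)+s\|a-b\|\le3s^2,
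\]
a contradiction.
\end{proof}

\begin{theorem}\label{main}
{\bf (Convergence without regularity).}
Let $A_1,\dots,A_p$ be nonempty closed sets, definable in an o-minimal structure.
\begin{itemize}
\item[(a)] Every bounded projection sequence with $h_k\to0$ converges, and $\sum_kh_k^2<\infty$. The limit lies in each set which is used infinitely often.
\item[(b)] Every $x^*\in\bigcap_iA_i$ has a neighborhood $U$ such that every projection sequence which enters $U$ converges. If $x_k\in U$, then
\begin{equation}\label{stay}
\sup_{l\ge k}\|x_l-x^*\|\le2\|x_k-x^*\|,\qquad\sum_{l\ge k}h_l^2\le3\|x_k-x^*\| .
\end{equation}
One can take $U=\ball(x^*,r/4)$ for any trapping radius $r$ at $x^*$.
\end{itemize}
\end{theorem}

\begin{proof}
1) Let $\bar x$ be an accumulation point and $r$ a trapping radius at $\bar x$. Take $k$ with $\|x_k-\bar x\|\le\frac14$ and $h_l\le\min\{r,\frac12\}$ for all $l\ge k$. Then $\|x_l-\bar x\|\le2\|x_k-\bar x\|$ for all $l\ge k$. Indeed, if this holds for $l$, then $x_{l+1}\in\ball(\bar x,1)$, and \eqref{fejer} applies to the chain from $x_k$ to $x_{l+1}$. Since $\|x_k-\bar x\|$ can be taken arbitrarily small, the sequence converges to $\bar x$. The first estimate in \eqref{fejer} gives $\sum_lh_l^2<\infty$. The last claim of (a) holds because the sets are closed.

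2) Let $x_k\in\ball(x^*,r/4)$. As $x^*$ lies in all the sets, $h_l\le\|x_l-x^*\|$ for every $l$. So if the first bound in \eqref{stay} holds up to index $l$, then $h_k,\dots,h_l\le r/2$ and $x_{l+1}\in\ball(x^*,1)$, and \eqref{fejer} gives the bound at $l+1$. The second bound now follows from \eqref{fejer}. In particular $h_l\to0$, and (a) applies.
\end{proof}

This turns the subsequence convergence of \cite[Section 7]{dil} into convergence, under the same hypotheses.

\begin{corollary}
{\bf (Alternating projections).}
Let $A,B$ be nonempty closed definable sets, with $A$ bounded. There is $\epsilon>0$ such that every sequence of alternating projections started at $a\in A$ with $d_B(a)<\epsilon$ converges to a point of $A\cap B$.
\end{corollary}

\begin{proof}
The interiors of the neighborhoods in Theorem \ref{main}(b) cover $A\cap B$. On the compact remainder of $A$, the function $d_B$ has a positive lower bound $\epsilon$.
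\end{proof}

\section{Subanalytic sets}\label{subanalytic}

Bounded subanalytic sets are definable in the polynomially bounded structure $\R_{\rm an}$; see \cite{vdm}. Theorem \ref{main} therefore extends to all closed subanalytic sets. For (a), intersect the sets with a large ball containing the sequence. For (b), intersect them with $\ball(x^*,2)$. This does not change the projections of points of $\ball(x^*,1)$, and by \eqref{stay} the sequence never leaves that ball. In the same way we may assume in the proofs below that the sets are compact.

By \eqref{quadratic}, a projection sequence with limit $\bar x$ then satisfies
\begin{equation}\label{tail}
\|x_k-\bar x\|^2\le c\,S_k,\qquad S_k=\sum_{l\ge k}h_l^2 .
\end{equation}
We also use that for $u_k\ge0$ and $\beta,\gamma>0$,
\begin{equation}\label{recursion}
u_k-u_{k+1}\ge\gamma u_{k+1}^{1+\beta}\ \text{ for large }k\quad\Longrightarrow\quad u_k=\cO(k^{-1/\beta}).
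\end{equation}
This holds because only $\cO(2^{i\beta})$ terms can lie in the interval $(2^{-i-1},2^{-i}]$.

\begin{theorem}\label{rate}
{\bf (Rate of convergence).}
Let $A_1,\dots,A_p$ be closed sets which are subanalytic, or definable in a polynomially bounded structure, and let $x^*\in\bigcap_iA_i$. There are a neighborhood $U$ of $x^*$ and $\rho>0$ such that every quasi-cyclic projection sequence which enters $U$ converges to some $\bar x\in\bigcap_iA_i$, with $\|x_k-\bar x\|=\cO(k^{-\rho})$.
\end{theorem}

\begin{proof}
1) Convergence to a point of $Z=\bigcap_iA_i$ follows from Theorem \ref{main}. We use the gauge $g(s)=s$. The set of pairs $(z,r)$ such that $r$ is a trapping radius at $z$ is then definable in the polynomially bounded structure. So is the function
\[
\Delta(x)=\inf\{\|x-z\|:\ z\in Z,\ \|x-z\|\le r/4\text{ for a trapping radius }r\text{ at }z\},
\]
where we put $\inf\emptyset=1$. By \eqref{stay}, $S_k\le3\Delta(x_k)$ whenever $\Delta(x_k)<1$.

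2) Every $z\in Z$ has a trapping radius by Lemma \ref{trap}, so $\Delta(x)\to0$ as $x\to z$. By compactness, the definable function
\[
\mu(t)=\sup\{\Delta(x):\max_id_{A_i}(x)\le t\}
\]
tends to $0$ as $t\to0^+$. By (O4), $\mu(t)\le Ct^\alpha$ for small $t\ge0$, with some $\alpha\in(0,1]$.

3) Each set contains one of the points $x_{k+1},\dots,x_{k+Q}$, so
\[
\max_id_{A_i}(x_k)\le h_k+\dots+h_{k+Q-1}\le\sqrt{Q(S_k-S_{k+Q})}.
\]
Hence $S_k^{2/\alpha}\le C'(S_k-S_{k+Q})$ for large $k$. Now \eqref{recursion}, applied to $u_k=S_{kQ}$, gives $S_k=\cO(k^{-\alpha/(2-\alpha)})$. By \eqref{tail} we may take $\rho=\alpha/(4-2\alpha)$.
\end{proof}

For two closed subanalytic sets $A,B$ we can name the exponent. Consider the function equal to $\frac12\|a-b\|^2$ on $A\times B$ and to $\infty$ elsewhere. It is subanalytic, has closed domain, and is continuous on its domain. By \cite[Theorem 3.1]{bolte}, near $(x^*,x^*)$ with $x^*\in A\cap B$ its subgradients have norm at least a constant times $\|a-b\|^{2\theta}$, for some $\theta\in[\frac12,1)$. With $\omega=4\theta-2\in[0,2)$ this gives $\gamma>0$ such that
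\begin{equation}\label{loja}
\max\big\{d(b-a,N_A^p(a)),\ d(a-b,N_B^p(b))\big\}\ge\gamma\|a-b\|^{1+\omega/2}
\end{equation}
for all $a\in A$ and $b\in B$ near $x^*$.

\begin{theorem}\label{two}
{\bf (Sharp rate for two sets).}
Let $A,B$ be closed and subanalytic, $x^*\in A\cap B$, and let $\omega\in[0,2)$ be any exponent for which \eqref{loja} holds near $x^*$. Every sequence of alternating projections which comes close enough to $x^*$ converges to some $\bar x\in A\cap B$. Convergence is R-linear if $\omega=0$, and otherwise
\[
\|x_k-\bar x\|=\cO\big(k^{-\frac{2-\omega}{2\omega}}\big).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{main} the sequence converges and stays as close to $x^*$ as we wish. We use a quantitative variant of the distance decrease argument of \cite{dil}. By symmetry suppose $a=x_k\in A$ and $b=x_{k+1}\in P_B(a)$. Let $\tilde a\in P_A(\frac{a+b}2)$. This point minimizes $\|\cdot-a\|^2+\|\cdot-b\|^2$ on $A$, so
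\[
\|\tilde a-a\|^2+\|\tilde a-b\|^2\le h_k^2,\qquad\|\tilde a-b\|\ge h_{k+1}.
\]
Since $a+b-2\tilde a\in N_A^p(\tilde a)$ and $a-b\in N_B^p(b)$, both distances in \eqref{loja} at the pair $(\tilde a,b)$ are at most $\|\tilde a-a\|$. Therefore
\[
h_k^2-h_{k+1}^2\ge\|\tilde a-a\|^2\ge\gamma^2h_{k+1}^{2+\omega}.
\]
If $\omega=0$, then $h_k$ and $S_k$ decay geometrically. Otherwise \eqref{recursion} gives $h_k^2=\cO(k^{-2/\omega})$, and so $S_k=\cO(k^{1-2/\omega})$. We conclude by \eqref{tail}.
\end{proof}

\begin{remark}
Inequality \eqref{loja} implies that $A,B$ intersect separably with exponent $\omega$ in the sense of \cite{nr}. The rate in Theorem \ref{two} is the one which \cite{nr} derives from that exponent under H\"older regularity. It equals $k^{-(1-\theta)/(2\theta-1)}$, the rate obtained in \cite{attouch} for a method with added proximal terms.
\end{remark}

\section{Examples}\label{examples}

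\begin{example}\label{funnel}
{\bf (Convergence with infinite length).}
In $\R^3=\R\times\mathbb C$ put $\phi(u)=u^2+iu^3$, and consider the four arcs $\gamma_j(u)=(u,i^j\phi(u))$, $0\le u\le1$, with $j$ taken modulo $4$. Let $A$ be the union of $\gamma_0$ and $\gamma_2$, and $B$ the union of $\gamma_1$ and $\gamma_3$. These sets are compact and semialgebraic, $A\cap B=\{0\}$, and
\[
\|\gamma_j(u)-\gamma_{j\pm1}(v)\|^2=(u-v)^2+|\phi(u)|^2+|\phi(v)|^2\mp2u^2v^2(u-v).
\]
Let $u>0$ be small and let $v$ minimize this expression, for either sign. Comparison with $v=u$ gives $|u-v|=\cO(u^2)$, and then stationarity gives $v=u-2u^3+\cO(u^4)<u$. For $0<v<u$ the upper sign yields the strictly smaller value. So alternating projections are forced to pass from $\gamma_j$ to $\gamma_{j+1}$, and they wind around the axis. Their parameters satisfy $u_{k+1}^{-2}-u_k^{-2}\to4$, whence
\[
\|x_{k+2}-x_k\|\ge|\phi(u_k)+\phi(u_{k+2})|\ge u_k^2\sim\frac1{4k}.
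\]
The sequence converges to $0$, but its parts in $A$ and in $B$ both have infinite length. The proof of \cite[Theorem 1]{nr} yields finite length, so its hypotheses fail here, whichever set is taken as the regular one.

The angle between consecutive steps tends to $90^\circ$. Thus $A,B$ intersect $0$-separably in the sense of \cite{nr}, although convergence is sublinear. So the exponent of \eqref{loja} in Theorem \ref{two} cannot be replaced by the exponent of separability.
\end{example}

\begin{example}
{\bf (The rate for two sets is attained).}
Let $\omega\in(0,2)$ be rational and $\nu=2/(2-\omega)$. Take $A=\R\times\{0\}$ and $B=\{(\xi,y):y\ge|\xi|^\nu\}$. For $a=(\xi',0)$ and $b=(\xi,\xi^\nu)$ with small $\xi\ge0$, the first distance in \eqref{loja} is $|\xi-\xi'|$, and the second is at least $\frac12|\xi-\xi'+\nu\xi^{2\nu-1}|$. Their maximum dominates a multiple of $|\xi-\xi'|+\xi^{2\nu-1}$, hence of $\|a-b\|^{2-1/\nu}$. The case $\xi<0$ is symmetric, and at interior points $b$ the second distance is $\|a-b\|$. So \eqref{loja} holds with exponent $\omega$.

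The iterates $(\xi_k,0)\in A$ with $\xi_0>0$ satisfy $\xi_k=\xi_{k+1}+\nu\xi_{k+1}^{2\nu-1}$. Hence $\xi_k$ has the exact order $k^{-1/(2\nu-2)}=k^{-(2-\omega)/(2\omega)}$.
\end{example}

\begin{example}
{\bf (Rates need polynomial boundedness).}
As in \cite[Section 7]{nr}, let $B$ be the epigraph of $f(\xi)=e^{-1/\xi^2}$, $f(0)=0$, and take $A=\R\times\{0\}$. These sets are definable in the o-minimal structure generated by the exponential function, so Theorem \ref{main} applies. For small $\xi_0>0$ the iterates $(\xi_k,0)\in A$ satisfy
\[
\xi_k-\xi_{k+1}=2\,\xi_{k+1}^{-3}f(\xi_{k+1})^2 .
\]
The right side is eventually smaller than any power of $\xi_{k+1}$, so $\xi_k\to0$ more slowly than any $k^{-\rho}$. The same formula shows that the squared steps after $(\xi_k,0)$ sum to $\cO(\xi_k^4)$. Thus \eqref{quadratic} fails, and a larger gauge is really needed in Theorem \ref{displacement}.
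\end{example}

\begin{example}
{\bf (The remaining hypotheses).}
The spiral of Bauschke and Noll \cite{bauschke-noll} shows that both parts of Theorem \ref{main} fail for general compact sets. The condition $h_k\to0$ in part (a), and the restriction to a neighborhood in part (b), are also needed. For $A=\{1,-1,5\}$ and $B=\{i,-i,5\}$ in $\mathbb C$, the periodic sequence $x_k=i^k$ is a sequence of alternating projections.
\end{example}

\end{document}
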